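\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\lsi}{\ell^{\frac{\infty}{2}}}
\newcommand{\Dp}{\Delta^{\vee,+}}
\newcommand{\Inv}{\mathrm{Inv}}
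\newcommand{\ev}{\mathrm{ev}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Macdonald polynomials and Hodge modules\\ on semi-infinite flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Macdonald polynomials of every simple algebraic group are, up to an explicit product, stable Euler characteristics on Drinfeld's spaces of quasi-maps. The sheaves involved are line bundles twisted by the Hodge-graded de Rham complex of the intersection cohomology module. This was conjectured by Braverman, Finkelberg and Shiraishi, who proved it for $SL_N$. We deduce it from an exact formula, valid in every degree and for every line bundle: the motivic Euler characteristics of the semi-infinite Richardson strata are the coefficients of one intertwiner of the double affine Hecke algebra. As a further application, the monic Macdonald polynomial is the sum of the motivic Euler characteristics of all spaces of rational curves in the flag manifold.
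\end{abstract}

\tableofcontents

\section{Introduction}

Our purpose is to recover the full two-parameter Macdonald polynomials, in all Lie types, from the geometry behind semi-infinite Bruhat order.

Semi-infinite Bruhat order is the closure order of the Iwahori orbits in the semi-infinite flag manifold of a simple group $G$ (see \cite{FFKM,KNS}). It also governs level-zero representations of the quantum affine algebra. The crystal basis of a level-zero extremal weight module consists of Lakshmibai--Seshadri paths for this order (\cite{INS}), and in classical types Ishii \cite{I} has translated both the order and the crystals into tableaux. For a dominant weight $\lambda$, the paths in the Demazure subcrystal attached to the identity have generating function
\begin{equation}\label{eq:t=0}
P_\lambda(q,0)\Big/\prod_{i\in I}(q;q)_{\la\alpha_i^\vee,\lambda\ra},
\end{equation}
where $P_\lambda(q,t)$ is the Macdonald polynomial (\cite{LNSSS,NS}). The same series counts the sections of a line bundle on a semi-infinite Schubert variety (\cite{BF,Kat,KNS}). All of these models see Macdonald polynomials only at $t=0$.

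Braverman, Finkelberg and Shiraishi \cite{BFS} proposed that the missing parameter records a Hodge filtration. For $G=SL_N$ they obtained $P_\lambda(q,t)$ from the de Rham complexes of Laumon's small resolutions of the spaces of quasi-maps. For general $G$ such resolutions are not available, and they conjectured that the intersection cohomology Hodge module can be used instead. To our knowledge this has remained open outside type $A$.

We establish the following for every simply connected simple group $G$ (see Theorems \ref{thm:Chev}, \ref{thm:curves} and \ref{thm:BFS}):
\begin{enumerate}[(I)]
\item a closed formula for the motivic Euler characteristic of every line bundle on every semi-infinite Richardson stratum,
\item a realization of the monic symmetric Macdonald polynomials by spaces of rational curves in $G/B$, and of nonsymmetric ones by Iwahori orbits, and
\item the conjecture of Braverman--Finkelberg--Shiraishi, with no restriction to simply-laced type.
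\end{enumerate}

We now state (III), in our own normalization. Let $\bQ^\beta$ be the projective variety of quasi-maps $\BP^1\to G/B$ of degree $\beta$. It carries line bundles $\CO(\lambda)$ and an action of a maximal torus and of loop rotation; the latter is recorded by $q$. Let $\IC$ be its intersection cohomology Hodge module, shifted so that it is the constant module in degree zero on the smooth locus. Set
\begin{equation}\label{eq:defIC}
\chi^{\IC}_\lambda(\bQ^\beta)=\sum_{k,p}(-1)^k\,t^p\,\mathrm{ch}\,\BH^k\bigl(\bQ^\beta,\ \mathrm{gr}^F_{-p}\mathrm{DR}(\IC)\otimes\CO(\lambda)\bigr).
\end{equation}
On a smooth variety this would be $\sum_p(-t)^p\,\mathrm{ch}\,\chi(\Omega^p\otimes\CO(\lambda))$. We prove that \eqref{eq:defIC} has a limit as $\beta\to\infty$, that the limit vanishes unless $\lambda$ is dominant, and that for dominant $\lambda$ it equals
\begin{equation}\label{eq:main}
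c_0(t)\prod_{\gamma\in\Dp}\frac{(t^{|\gamma|};q)_{\la\gamma,\lambda\ra}}{(qt^{|\gamma|-1};q)_{\la\gamma,\lambda\ra}}\ P_\lambda(q,t).
\end{equation}
Here $\gamma$ runs over the positive coroots, $|\gamma|$ is the height, and
\begin{equation}\label{eq:c0}
c_0(t)=\prod_{\gamma\in\Dp}\frac1{1-t^{|\gamma|}}\prod_{\gamma\in\Dp,\ |\gamma|>1}\frac1{1-t^{|\gamma|-1}}.
\end{equation}
At $t=0$, \eqref{eq:main} reduces to \eqref{eq:t=0}. Our results concern Euler characteristics; we prove nothing about the individual cohomology groups.

The proof avoids resolutions of $\bQ^\beta$ adapted to the type. A Laurent polynomial loop in $G/U$ has an Iwahori position $x$ at $0$ and a position $y$ at $\infty$, both in the affine Weyl group. We collect the motivic Euler characteristics of the strata with fixed $x$ into one element of a completed double affine Hecke algebra. A computation with $SL_2$ shows that this element intertwines Cherednik's operators $Y^\xi$, which determines it up to a scalar series. For regular dominant $\lambda$ the scalar is read off from the highest weight. For other $\lambda$ it follows by interpolation.

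Several ideas come from earlier work. On finite flag manifolds, Demazure--Lusztig operators act on motivic Chern classes by \cite{AMSS}, and the corresponding Chevalley formula is in \cite{MNS}. Estimates for the weights of motivic Chern classes, of the kind used in \S\ref{ss:highest}, appear in \cite{FRW}. The nil-DAHA structure on the $K$-theory of the semi-infinite flag manifold is studied in \cite{KNS,O}. For $\lambda=0$ our generating series are the motivic Eisenstein series of $\BP^1$ (see \cite{FFKM,Kap}), and Lemma \ref{lem:FE} plays the role of their functional equation.

In \S\ref{s:prel} we fix conventions and collect what we need about double affine Hecke algebras and motivic Chern classes. Section \ref{s:Chev} contains (I), and \S\ref{s:Mac} contains (II) and (III).

\paragraph{Notation.}
For $n\geq0$ we write $(a;q)_n=\prod_{k=0}^{n-1}(1-aq^k)$ and $(a;q)_{-n}=\prod_{k=1}^{n}(1-aq^{-k})^{-1}$. Varieties are complex and quasi-projective. Characters are taken dually: a line of weight $\mu$ has character $e^{-\mu}$.

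\section{Preliminaries}\label{s:prel}

\subsection{Untwisted affine root data}

Let $G$ be simple and simply connected, with opposite Borel subgroups $B=HU$ and $B^-$. We use the standard symbols $\alpha_i,\alpha_i^\vee,\varpi_i$ $(i\in I)$, $P\supset P^+$, $Q^\vee\supset Q_+^\vee$, $\rho$, $\rho^\vee$, and $W\ni w_0$. The set of positive coroots is $\Dp$. For $\xi\in Q^\vee$ and $\lambda\in P$, put $|\xi|=\la\xi,\rho\ra$ and $\lambda_\xi=\la\xi,\lambda\ra$.

Let $I_\af=I\sqcup\{0\}$ and $\alpha_0=\delta-\theta$, where $\theta$ is the highest root. The affine Weyl group $W_\af=\la r_i\mid i\in I_\af\ra=W\ltimes Q^\vee$ acts on $P\oplus\BZ\delta$ by $wt_\xi\lambda=w\lambda-\lambda_\xi\delta$. The semi-infinite length is $\lsi(wt_\xi)=\ell(w)+2|\xi|$; it equals $\ell(wt_\xi)$ if $\xi$ is dominant. We have $\lsi(r_ix)=\lsi(x)\pm1$, with the plus sign exactly when $\la\alpha_i^\vee,x\rho\ra>0$. In that case $x\prec r_ix$ in semi-infinite Bruhat order (see \cite[\S2.3]{I}).

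\subsection{Double affine Hecke algebras}

We refer to \cite[Chapters 3--5]{M} for the facts in this subsection; see also \cite{C}. Our $e^\mu$ and $T_i$ are the $X^{-\mu}$ and $t^{1/2}T_i$ of \cite{M}.

Let $\BK=\BQ(q,t^{1/2})$ and $\CA=\bigoplus_{\mu\in P}\BK e^\mu$, and put $e^\delta=q^{-1}$, so that $W_\af$ acts on $\CA$. The algebra $\BH$ is generated by $\CA$ and the Hecke algebra of $W_\af$, subject to $(T_i-t)(T_i+1)=0$ and
\begin{equation}\label{eq:cross}
T_if=r_i(f)T_i+(t-1)\frac{f-r_i(f)}{1-e^{-\alpha_i}}\qquad(f\in\CA,\ i\in I_\af).
\end{equation}
It contains the group algebra $\BK[Y]=\bigoplus_{\xi\in Q^\vee}\BK Y^\xi$, where $Y^\xi=t^{-|\xi|}T_{t_\xi}$ for dominant $\xi$. The elements $e^\mu T_wY^\xi$ $(w\in W)$ form a basis of $\BH$. For $x=wt_\xi$ put
\[
Z^\xi=t^{-|\xi|}Y^\xi,\qquad \bT_x=t^{|\xi|}T_wY^\xi,\qquad \bb_x=t^{-\lsi(x)}\bT_x=t^{-\ell(w)}T_wZ^\xi .
\]
For sufficiently dominant $\zeta$ we have $\bT_xT_{t_\zeta}=T_{xt_\zeta}$. Hence, if $x\prec r_ix$, then
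\begin{equation}\label{eq:periodic}
T_i\bT_x=\bT_{r_ix},\qquad T_i\bb_x=t\,\bb_{r_ix},\qquad T_i\bb_{r_ix}=\bb_x+(t-1)\bb_{r_ix}.
\end{equation}

The polynomial representation of $\BH$ on $\CA$ is defined by $T_i\cdot1=t$, so that $Z^\xi\cdot1=1$. For $\lambda\in P^+$, let $\CA_{<\lambda}$ be the span of those $e^\mu$ whose dominant conjugate is strictly below $\lambda$ in dominance order. By \eqref{eq:cross} it is stable under $T_i^{\pm1}$ for $i\in I$, and for $\mu\in W\lambda$,
\begin{equation}\label{eq:Tmu}
T_i\cdot e^\mu\in e^{r_i\mu}+\CA_{<\lambda}\ \text{ if }\la\alpha_i^\vee,\mu\ra<0,\qquad T_i\cdot e^\mu=te^\mu\ \text{ if }\la\alpha_i^\vee,\mu\ra=0.
\end{equation}
The Macdonald polynomial $P_\lambda=P_\lambda(q,t)$ is the unique $W$-invariant joint eigenvector of $\BK[Y]^W$ in $\sum_{\mu\in W\lambda}e^\mu+\CA_{<\lambda}$. We write $E_{w_0\lambda}$ for the nonsymmetric Macdonald polynomial that is the unique joint eigenvector of $\BK[Y]$ in $e^{w_0\lambda}+\CA_{<\lambda}$.

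The group $\widetilde W=W\ltimes\{\tau_\lambda\mid\lambda\in P\}$ acts faithfully on $\BK[Y]$ by
\begin{equation}\label{eq:dualact}
w\tau_\lambda(Y^\xi)=q^{-\lambda_\xi}Y^{w\xi}.
\end{equation}
It is the extended affine Weyl group of the \emph{dual roots} $q^{-n}Y^\gamma$, where $n\in\BZ$ and $\gamma$ is a coroot. Such a root is positive if $n>0$, or if $n=0$ and $\gamma\in\Dp$. Let $a_j$ and $s_j$ be the simple dual roots and their reflections; for $i\in I$ we have $a_i=Y^{\alpha_i^\vee}$ and $s_i=r_i$. For $u\in\widetilde W$, let $\Inv(u)$ be the set of positive dual roots that $u$ makes negative. By \eqref{eq:dualact},
\begin{equation}\label{eq:Inv}
\Inv(w_0\tau_\lambda)=\bigcup_{\gamma\in\Dp}\Bigl(\{q^{-k}Y^{-\gamma}\mid 1\le k<\lambda_\gamma\}\cup\{q^kY^\gamma\mid\lambda_\gamma\le k\le0\}\Bigr).
\end{equation}

Let $\BK[Y]_\loc$ be obtained from $\BK[Y]$ by inverting $1-a$ and $1-ta$ for all dual roots $a$. Let $\BH_\loc=\bigoplus_u\sigma_u\BK[Y]_\loc$ be its smash product with $\widetilde W$, so that $\sigma_u\sigma_v=\sigma_{uv}$ and $\sigma_ug=u(g)\sigma_u$. We use Cherednik's duality theorem in the following form.

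\begin{thm}[see {\cite[\S\S3.5, 4.3, 4.7]{M}}]\label{thm:dual}
The subalgebra of $\BH$ generated by $\CA$ and the $T_i$, $i\in I$, is the Hecke algebra of $\widetilde W$. Its standard basis $T^\vee_u$ satisfies $T^\vee_w=T_w$ for $w\in W$ and $T^\vee_{\tau_\lambda}=t^{\la\rho^\vee,\lambda\ra}e^\lambda$ for $\lambda\in P^+$. There is an embedding of algebras $\BH\subset\BH_\loc$ which is the identity on $\BK[Y]$, and under which
\[
T^\vee_{s_j}=t+\frac{t-a_j}{1-a_j}\,(\sigma_{s_j}-1),\qquad T^\vee_\pi=\sigma_\pi\ \text{ if }\ell(\pi)=0 .
\]
\end{thm}

\subsection{Intertwiners}

Solving for $\sigma_{s_j}$ gives
\begin{equation}\label{eq:sigma}
\sigma_{s_j}(1-ta_j)=T^\vee_{s_j}(1-a_j)-(1-t)a_j .
\end{equation}

\begin{lem}\label{lem:tri}
For $u\in\widetilde W$ we have
\[
\sigma_u\prod_{a\in\Inv(u)}(1-ta)\ \in\ T^\vee_u\prod_{a\in\Inv(u)}(1-a)+\sum_{v<u}T_v^\vee\,\BK[Y].
\]
\end{lem}

\begin{proof}
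This is clear in length zero. Let $u=s_ju'$ with $\ell(u)=\ell(u')+1$, and put $b=u'^{-1}(a_j)$. Then $\Inv(u)=\Inv(u')\sqcup\{b\}$, and \eqref{eq:sigma} gives $\sigma_u(1-tb)=T^\vee_{s_j}\sigma_{u'}(1-b)-(1-t)\sigma_{u'}b$. Now use induction.
\end{proof}

In particular $\BH_\loc=\BH\otimes_{\BK[Y]}\BK[Y]_\loc$. Let $\BL$ be the ring of power series in the $Y^{\alpha_i^\vee}$ over $\BK$, with these variables inverted. It is a domain containing $\BK[Y]_\loc$. Put
\[
\widehat\BH=\BH\otimes_{\BK[Y]}\BL=\bigoplus_{\mu\in P,\ w\in W}e^\mu T_w\,\BL=\bigoplus_{u\in\widetilde W}\sigma_u\BL .
\]
This is an $(\BH,\BL)$-bimodule. Each of its elements is uniquely a formal sum $\sum_{y\in W_\af}f_y\bb_y$ with $f_y\in\CA$. For $\lambda\in P$, define a unit of $\BK[Y]_\loc$ by
\begin{equation}\label{eq:D}
D_\lambda=\prod_{\gamma\in\Dp}\frac{(qY^\gamma;q)_{\lambda_\gamma-1}}{(qt^{-1}Y^\gamma;q)_{\lambda_\gamma-1}} .
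\end{equation}

For $\lambda\in P^+$, let $w_\lambda$ be the longest element of the stabilizer $W_\lambda$, and let $w^\lambda=w_0w_\lambda$. Let $D^\circ_\lambda$ be the part of the product \eqref{eq:D} with $\lambda_\gamma>0$. Put
\[
u_\lambda^\circ=w^\lambda\tau_\lambda,\qquad h_\lambda=t^{\la\rho^\vee,\lambda\ra-\ell(w^\lambda)}\,\sigma_{u_\lambda^\circ}\,(D_\lambda^\circ)^{-1}.
\]

\begin{lem}\label{lem:h}
Let $\lambda\in P^+$.
\begin{enumerate}[(1)]
\item $T_{(w^\lambda)^{-1}}h_\lambda\in e^\lambda+\sum_{w\in W}\CA_{<\lambda}T_w\BL$.
\item $h_\lambda\prod_{\gamma\in\Dp}\prod_{1\le k<\lambda_\gamma}(1-q^kY^\gamma)\in\BH$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u=u_\lambda^\circ$. By \eqref{eq:dualact}, $\Inv(u)=\{q^{-k}Y^{-\gamma}\mid\gamma\in\Dp,\ 1\le k<\lambda_\gamma\}$. Therefore
\[
\ell(u)=2\la\rho^\vee,\lambda\ra-\ell(w^\lambda),\qquad\prod_{a\in\Inv(u)}\frac{1-a}{1-ta}=t^{-\ell(u)}D_\lambda^\circ .
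\]
Lemma \ref{lem:tri} now gives (2), and shows that $h_\lambda\in t^{-\la\rho^\vee,\lambda\ra}T_u^\vee+\sum_{v<u}T_v^\vee\BL$. Lengths add in $\tau_\lambda=(w^\lambda)^{-1}u$, so $T_{(w^\lambda)^{-1}}T^\vee_u=t^{\la\rho^\vee,\lambda\ra}e^\lambda$.

Both $u$ and $u^{-1}$ keep every $a_i$, $i\in I$, positive. Thus $u$ is the shortest element of $W\tau_\lambda W$, and each $v<u$ lies in $W\tau_\nu W$ for some dominant $\nu<\lambda$. Then $T_v^\vee$ is a combination of products $T_we^\nu T_{w'}$ with $w,w'\in W$. By \eqref{eq:cross} these lie in $\sum_w\CA_{<\lambda}T_w$, which proves (1).
\end{proof}

Let $\be=\sum_{w\in W}T_w$, and define
\[
\ev:\widehat\BH\to\CA\otimes\BL,\qquad\ev(fT_wg)=t^{\ell(w)}fg\quad(f\in\CA,\ w\in W,\ g\in\BL).
\]
Thus $\ev(f\bb_{wt_\xi})=fZ^\xi$. For $h\in\BH$, setting $Z=1$ in $\ev(h)$ gives $h\cdot1$.

\begin{lem}\label{lem:FE}
\begin{enumerate}[(1)]
\item If $u=wu'$ with $w\in W$ and $\ell(u)=\ell(w)+\ell(u')$, then
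\[
\be\,\sigma_u=\be\,\sigma_{u'}\prod_{a\in\Inv(u)\setminus\Inv(u')}\frac{t-a}{1-ta}.
\]
\item For $h\in\BH_\loc$ and $i\in I$ we have $\ev(h\sigma_{s_i})=s_i(\ev(h))\,\dfrac{t-a_i}{1-ta_i}$, where $s_i$ acts only on the variables $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $T_i$ by $t$ in the right side of \eqref{eq:sigma} gives $t-a_i$. Since $\be T_i=t\be$, we obtain $\be\sigma_{s_i}=\be(t-a_i)/(1-ta_i)$, and (1) follows by induction on $\ell(w)$. For (2), write $fT_wg\sigma_{s_i}=fT_w\sigma_{s_i}s_i(g)$ and use \eqref{eq:sigma} in the same way.
\end{proof}

\subsection{Quasi-maps and motivic Euler characteristics}

Let $V_i$ be the fundamental $G$-modules, with highest weight vectors $v_i$. We embed $G/U$ in $\prod_iV_i$ as the orbit of $(v_i)_i$. Put
\[
\bP=\prod_{i\in I}\BP\bigl(V_i[z,z^{-1}]\bigr),\qquad\CO(\lambda)=\boxtimes_i\,\CO(\la\alpha_i^\vee,\lambda\ra).
\]
The group $G(\BC[z,z^{-1}])$ acts on $\bP$. So does $\widetilde H=H\times\BC^\times$, where $z$ has weight $-\delta$.

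Let $\bQ\subset\bP$ be the closed subset of those $\phi=([\phi_i])_i$ with $\phi(z)\in G/U$ for all but finitely many $z$. Let $\bM\subset\bQ$ be the subset where this holds for all $z\in\BC^\times$. The fixed locus in $\bQ$ of $H$, or of any regular cocharacter of $H$, is the disjoint union of the sets
\[
F_w=\{([g_i(z)\,wv_i])_i\mid 0\neq g_i\in\BC[z,z^{-1}]\}\qquad(w\in W).
\]
The $\widetilde H$-fixed points are $p_x=([z^{\la\xi,\varpi_i\ra}wv_i])_i$ for $x=wt_\xi\in W_\af$. The fiber of $\CO(\lambda)$ at $p_x$ has character $e^{x\lambda}$.

For $\beta\in Q_+^\vee$, Drinfeld's space $\bQ^\beta\subset\bQ$ is defined by requiring each $\phi_i$ to be a polynomial in $z$ of degree at most $\la\beta,\varpi_i\ra$. It contains the space $\bM^\beta$ of maps $\BP^1\to G/B$ of degree $\beta$ as a dense open subset.

Let $S$ be an $\widetilde H$-variety with an equivariant morphism to a finite-dimensional part of $\bQ$. We denote by $\chi_\lambda(S)\in\BZ[q^{\pm1},t][P]$ the equivariant Euler characteristic of $\CO(\lambda)$ times the motivic Chern class of this morphism, with parameter $-t$ (\cite{BSY}; see \cite{AMSS,FRW} for the equivariant version). It has two defining properties. It is additive under $\widetilde H$-stable locally closed decompositions, and for smooth projective $X$,
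\[
\chi_\lambda(X)=\sum_p(-t)^p\,\mathrm{ch}\,\chi\bigl(X,\Omega_X^p\otimes\CO(\lambda)\bigr).
\]
By equivariant resolution of singularities and induction on dimension, the class of $S$ is an integer combination of classes of smooth projective varieties over $\bQ$.

For smooth projective $X$, each component $C$ of $X^{\widetilde H}$ maps to a single point $p_{x_C}$. The localization formula reads
\begin{equation}\label{eq:loc}
\chi_\lambda(X)=\sum_Ce^{x_C\lambda}\int_C\omega_C\prod_L\frac{1-tL}{1-L}.
\end{equation}
Here $\omega_C\in H^*(C,\BQ)[t]$ depends only on $C$, and $L$ runs over the formal line summands of the conormal bundle of $C$. We identify $L$ with $e^\nu\exp c_1(L)$, where $\nu$ is the corresponding tangent weight.

For a cocharacter $\eta$ of $H$, let $\deg_\eta$ be the degree function on $\mathrm{Frac}\,\CA$ with $\deg_\eta e^\mu=\la\eta,\mu\ra$ and $\deg_\eta\BK^\times=0$. When $(1-tL)/(1-L)$ is expanded in the nilpotent class $c_1(L)$, all coefficients have $\deg_\eta\le0$. Call a function $P\to\mathrm{Frac}\,\CA$ an \emph{exponential sum} if it is a finite linear combination of homomorphisms $P\to\CA^\times$. From \eqref{eq:loc} we obtain the next lemma.

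\begin{lem}\label{lem:loc}
The function $\lambda\mapsto\chi_\lambda(S)$ is an exponential sum. If $e^\mu$ occurs in $\chi_\lambda(S)$, then $\mu$ lies in the convex hull of $W\lambda$.
\end{lem}

\section{A formula for semi-infinite Richardson strata}\label{s:Chev}

A point $\phi\in\bM$ defines a map $\BC^\times\to G/B$, which extends to $\bar\phi:\BP^1\to G/B$. For $x=wt_\xi$ and $y=vt_\zeta$, let $\bM_{x,y}\subset\bM$ be defined by the following conditions:
\begin{itemize}
\item the lowest power of $z$ in $\phi_i$ is $\la\xi,\varpi_i\ra$ for all $i$, and $\bar\phi(0)\in B^-wB/B$;
\item the highest power of $z$ in $\phi_i$ is $\la\zeta,\varpi_i\ra$ for all $i$, and $\bar\phi(\infty)\in BvB/B$.
\end{itemize}
This is a finite-dimensional variety, and it is empty unless $\zeta-\xi\in Q_+^\vee$. We have $\bM^\beta=\bigsqcup_{w,v\in W}\bM_{w,vt_\beta}$.

Let $\mathbf I^-\subset G(\BC[[z]])$ and $\mathbf I^+\subset G(\BC[[z^{-1}]])$ be the preimages of $B^-$ and $B$. A formal arc in $G/U$ lifts to $G$. So, by the Bruhat decomposition, the two conditions say that $\phi\in\mathbf I^-p_x$ near $0$ and $\phi\in\mathbf I^+p_y$ near $\infty$.

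Put
\[
m_{x,y}(\lambda)=\chi_\lambda(\bM_{x,y}),\qquad\Phi_x^\lambda=\sum_{y\in W_\af}m_{x,y}(\lambda)\,\bb_y .
\]
By Lemma \ref{lem:loc}, only finitely many $e^\mu$ occur in $\Phi_x^\lambda$. Hence $\Phi_x^\lambda\in\widehat\BH$.

\begin{thm}\label{thm:Chev}
For all $\lambda\in P$ and $x\in W_\af$,
\[
\Phi_x^\lambda\,D_\lambda=t^{\la\rho^\vee,\lambda\ra-\ell(w_0)}\ \bT_{xw_0}\,\sigma_{w_0\tau_\lambda}.
\]
\end{thm}

By \eqref{eq:sigma}, the right side is an explicit finite product along a reduced word for $w_0\tau_\lambda$, like the products expanded in \cite{RY}. We prove the theorem in \S\ref{ss:proofChev}, after two geometric preparations.

\subsection{The rank one recursion}

\begin{prop}\label{prop:rec}
If $i\in I_\af$ and $x\prec r_ix$, then $T_i\Phi^\lambda_{r_ix}=\Phi^\lambda_x$.
\end{prop}

\begin{proof}
Write $r=r_i$, $\alpha=\alpha_i$, and $c_\pm=(1-te^{\mp\alpha})/(1-e^{\mp\alpha})$. Then $c_++c_-=1+t$ and $c_--1=(t-1)/(1-e^{-\alpha})$. Fix $y$ with $y\prec ry$, and put $A=m_{rx,y}$ and $A'=m_{rx,ry}$. By \eqref{eq:cross} and \eqref{eq:periodic}, we must show that
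\begin{align}
m_{x,y}&=r(A')+(c_--1)(A-r(A)),\label{eq:rec1}\\
m_{x,ry}&=t\,r(A)+(t-1)\,r(A')+(c_--1)(A'-r(A')).\label{eq:rec2}
\end{align}

Let $K$ be the group generated by $\widetilde H$ and the root subgroups for $\pm\alpha$. The orbit $Kp_x$ is a projective line. Its fixed points are $+=p_x$ and $-=p_{rx}$, with tangent weights $-\alpha$ and $\alpha$. Let $\mathbf U^-$ be the pro-unipotent radical of the parahoric subgroup generated by $\mathbf I^-$ and $K$. Then
\[
\mathbf U^-Kp_x=\mathbf I^-p_x\sqcup\mathbf I^-p_{rx}.
\]
Project each $\phi_j$ onto the weight spaces with weights in $x\varpi_j+\BZ\alpha$. This sends $nkp_x$, for $n\in\mathbf U^-$ and $k\in K$, to $kp_x$. The same construction applies at $\infty$. Hence the set
\[
S=\bM_{x,y}\sqcup\bM_{x,ry}\sqcup\bM_{rx,y}\sqcup\bM_{rx,ry}
\]
is $K$-stable, and it has $K$-equivariant morphisms $\pi_0,\pi_\infty:S\to\BP^1$. The first index is $rx$ exactly when $\pi_0=-$. The second index is $y$ exactly when $\pi_\infty=+$.

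These conditions cut any $K$-variety over $\bQ\times\BP^1\times\BP^1$ into four pieces, and \eqref{eq:rec1}--\eqref{eq:rec2} are additive in the variety. By $K$-equivariant resolution we may therefore replace $S$ by a smooth projective $K$-variety $X$. By homogeneity, $\pi_0$ and $\pi_\infty$ are then smooth, and $(\pi_0,\pi_\infty)$ is smooth over the complement of the diagonal.

For $a,b\in\{+,-\}$, let $c_ac_bf_{ab}$ be the sum of the terms of \eqref{eq:loc} for the components of $X^{\widetilde H}$ over $(a,b)$. The $K$-action gives $r(f_{ab})=f_{-a,-b}$. Passing to a smooth fiber over a fixed point $a\in\BP^1$ divides each local term by $c_a$. Applying this to $\pi_0^{-1}(-)\cap\pi_\infty^{-1}(+)$, to $\pi_0^{-1}(-)$, and to $\pi_\infty^{-1}(+)$, we find
\[
A=f_{-+},\qquad A+A'=c_+f_{-+}+c_-f_{--},\qquad A+m_{x,y}=c_-f_{-+}+c_+f_{++}.
\]
Applying $r$ to the second equation gives $c_+f_{++}=r(A')-(c_--1)r(A)$. The third equation then becomes \eqref{eq:rec1}. Finally,
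\[
m_{x,y}+m_{x,ry}+A+A'=\sum_{a,b}c_ac_bf_{ab}=c_-(A+A')+c_+\,r(A+A').
\]
Subtracting \eqref{eq:rec1} and using $c_++c_-=1+t$ gives \eqref{eq:rec2}.
\end{proof}

\subsection{The highest weight}\label{ss:highest}

\begin{prop}\label{prop:top}
Let $\lambda$ be regular dominant and let $\beta\in Q_+^\vee$. The coefficient of $e^\lambda$ in $m_{e,t_\beta}(\lambda)$ is $1$ if $\beta=0$, and is $0$ otherwise.
\end{prop}

\begin{proof}
We have $\bM_{e,e}=\{p_e\}$. For $\beta\neq0$ the set $\bM_{e,t_\beta}$ is disjoint from $F_e$, since $\bar\phi$ is not constant on it. Fix a regular dominant cocharacter $\eta$. By additivity, it suffices to show that $\deg_\eta\chi_\lambda(S)<\la\eta,\lambda\ra$ for every smooth irreducible $\widetilde H$-stable $S\subset\bQ\setminus F_e$.

Choose a smooth projective equivariant compactification $X$ of $S$, with a morphism $f:X\to\bQ$ extending the inclusion. We may assume that $X\setminus S$ is a simple normal crossings divisor, with components $X_j$. Put $L_j=\CO(-X_j)$. By inclusion--exclusion over the intersections of the $X_j$, we obtain $\chi_\lambda(S)$ from \eqref{eq:loc} by multiplying each integrand by
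\begin{equation}\label{eq:bdry}
\prod_j\Bigl(1-\frac{1-L_j}{1-tL_j}\Bigr)=\prod_j\frac{(1-t)L_j}{1-tL_j}.
\end{equation}
Each of these factors has $\deg_\eta\le0$. If $f(C)\not\subset F_e$, then $\la\eta,x_C\lambda\ra<\la\eta,\lambda\ra$, and the term for $C$ has the required degree.

Suppose that $f(C)\subset F_e$. Let $X^+$ be the set of points whose limit under $\eta(s)$, as $s\to0$, lies in the component of $X^\eta$ containing $C$. By Bia{\l}ynicki-Birula's theorem, $X^+$ is smooth and irreducible. Its tangent space at a point of $C$ is the sum of the weight spaces with $\la\eta,\nu\ra\ge0$.

In $\bQ$, the limit as $s\to0$ selects the lowest $\eta$-weight part of each $\phi_i$. Since $\varpi_i$ is the highest weight of $V_i$, a point whose limit is in $F_e$ already lies in $F_e$. Thus $f(X^+)\subset F_e$, so $X^+$ misses $S$. Being irreducible, it lies in some $X_j$. The normal weight $\nu$ of this $X_j$ along $C$ therefore satisfies $\la\eta,\nu\ra<0$, and the $j$-th factor of \eqref{eq:bdry} has negative degree. So the term for $C$ again has degree less than $\la\eta,\lambda\ra$.
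\end{proof}

\subsection{Proof of Theorem \ref{thm:Chev}}\label{ss:proofChev}

\noindent\emph{Step 1: the intertwining property.}
We have $y\prec r_iy$ if and only if $r_iyw_0\prec yw_0$. So Proposition \ref{prop:rec} gives $T_i\Phi^\lambda_{yw_0}=\Phi^\lambda_{r_iyw_0}$ whenever $y\prec r_iy$. The $T_i$ are invertible, so comparison with \eqref{eq:periodic} shows that
\begin{equation}\label{eq:gen}
\Phi^\lambda_{yw_0}=\bT_y\Phi^\lambda_{w_0}\qquad(y\in W_\af).
\end{equation}
It therefore suffices to treat $x=w_0$.

Multiplying each $\phi_i$ by $z^{\la\xi,\varpi_i\ra}$ maps $\bM_{x,y}$ isomorphically onto $\bM_{xt_\xi,yt_\xi}$, and twists $\CO(\lambda)$ by $q^{\lambda_\xi}$. Thus $\Phi^\lambda_{xt_\xi}=q^{\lambda_\xi}\Phi^\lambda_xZ^\xi$. Take $y=t_\xi$ in \eqref{eq:gen}, and use $t_\xi w_0=w_0t_{w_0\xi}$ and $|w_0\xi|=-|\xi|$. This gives
\[
Y^\xi\,\Phi^\lambda_{w_0}=\Phi^\lambda_{w_0}\,q^{\la w_0\xi,\lambda\ra}Y^{w_0\xi}=\Phi^\lambda_{w_0}\,(w_0\tau_\lambda)^{-1}(Y^\xi).
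\]
Expand $\Phi^\lambda_{w_0}$ in the basis $\sigma_u$. We have $Y^\xi\sigma_u=\sigma_u\,u^{-1}(Y^\xi)$, the action of $\widetilde W$ is faithful, and $\BL$ is a domain. Hence $\Phi^\lambda_{w_0}\in\sigma_{w_0\tau_\lambda}\BL$.

\medskip\noindent\emph{Step 2: regular dominant weights.}
In this case $u_\lambda^\circ=w_0\tau_\lambda$ and $D_\lambda^\circ=D_\lambda$. So $\Phi^\lambda_{w_0}=h_\lambda g$ for some $g\in\BL$, and $\Phi^\lambda_e=T_{w_0}h_\lambda g$ by \eqref{eq:gen}. Compare the coefficients of the $\BL$-basis element $e^\lambda T_e$. On the left it is $1$, by Proposition \ref{prop:top}. On the right it is $g$, by Lemma \ref{lem:h} (1). Thus $\Phi^\lambda_{w_0}=h_\lambda$, which is the assertion.

\medskip\noindent\emph{Step 3: arbitrary weights.}
Put $\Psi^\lambda=t^{\ell(w_0)-\la\rho^\vee,\lambda\ra}\Phi^\lambda_{w_0}D_\lambda$. The factor of $D_\lambda$ indexed by $\gamma$ is
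\[
\frac{(qY^\gamma;q)_\infty}{(qt^{-1}Y^\gamma;q)_\infty}\cdot\frac{(q^{\lambda_\gamma}t^{-1}Y^\gamma;q)_\infty}{(q^{\lambda_\gamma}Y^\gamma;q)_\infty}.
\]
By the $q$-binomial theorem this is a power series in $Y^\gamma$ whose coefficients are exponential sums in $\lambda$. Together with Lemma \ref{lem:loc}, this shows that the coefficient of each $\bb_y$ in $\Psi^\lambda$ is an exponential sum in $\lambda$. It vanishes unless $y\in Wt_\zeta$ with $\zeta\in Q^\vee_+$.

Fix $\mu\in P$. The automorphism $\tau_\mu$ extends to $\BL$, so right multiplication by $\sigma_{\tau_\mu}$ extends to $\widehat\BH$. It is given by
\[
f\bb_{wt_\zeta}\longmapsto q^{\mu_\zeta}f\,(\bb_w\sigma_{\tau_\mu})Z^\zeta .
\]
The exponents of $Y$ in the finitely many elements $\bb_w\sigma_{\tau_\mu}$ lie in one translate of $Q_+^\vee$. So each coefficient of $\Psi^\lambda\sigma_{\tau_\mu}$ is a finite $\CA$-linear combination, independent of $\lambda$, of coefficients of $\Psi^\lambda$.

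It follows that each coefficient of $\Psi^{\lambda+\mu}-\Psi^\lambda\sigma_{\tau_\mu}$ is an exponential sum in $\lambda$. By Step 2 it vanishes on a translate of $P^+$. By the linear independence of characters of the monoid $P^+$, it vanishes identically. Consequently $\Psi^\lambda=\Psi^\rho\sigma_{\tau_{\lambda-\rho}}=\sigma_{w_0\tau_\lambda}$ for every $\lambda\in P$.\qed

\section{Macdonald polynomials}\label{s:Mac}

We now sum Theorem \ref{thm:Chev} over all degrees. A sequence in $\BZ[q^{\pm1},t][P]$ is said to converge if the coefficient of each power of $t$ converges $q$-adically. The notation $\beta\to\infty$ means that $\la\beta,\varpi_i\ra\to\infty$ for all $i\in I$.

\begin{thm}\label{thm:curves}
For $\lambda\in P^+$ we have
\[
\sum_{\beta\in Q_+^\vee}\chi_\lambda(\bM^\beta)=P_\lambda(q,t).
\]
If $\lambda$ is also regular and $w\in W$, then $\sum_{y\in W_\af}\chi_\lambda(\bM_{w,y})=T_{ww_0}\cdot E_{w_0\lambda}$. Both sums converge $t$-adically.
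\end{thm}

\begin{thm}\label{thm:BFS}
For every $\lambda\in P$, the limit $\lim_{\beta\to\infty}\chi_\lambda^{\IC}(\bQ^\beta)$ exists. It is zero if $\lambda\notin P^+$, and it equals \eqref{eq:main} if $\lambda\in P^+$.
\end{thm}

Call a binomial $1-q^kt^hZ^\gamma$, with $\gamma\in\Dp$, \emph{small} if $h>0$, or if $h=0$ and $k>0$. Both proofs use the following observation.

\begin{rem}\label{rem:conv}
Suppose that a power series in $Z$ over $\BZ[q^{\pm1},t][P]$ is a polynomial divided by a product of small binomials. Expanding the geometric series shows that its coefficients are summable, and that their sum is the value of the rational function at $Z=1$. If $h>0$ in every binomial, the sum converges $t$-adically.
\end{rem}

\subsection{Proof of Theorem \ref{thm:curves}}

For $\lambda\in P$, put $\mathsf M_\lambda=\sum_\beta\chi_\lambda(\bM^\beta)Z^\beta=\ev\bigl(\sum_{w\in W}\Phi^\lambda_w\bigr)$. Theorem \ref{thm:Chev} gives
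\begin{equation}\label{eq:M}
\mathsf M_\lambda D_\lambda=t^{\la\rho^\vee,\lambda\ra-\ell(w_0)}\,\ev(\be\,\sigma_{w_0\tau_\lambda}).
\end{equation}

Now let $\lambda\in P^+$. We have $w_0\tau_\lambda=(w_0w_\lambda w_0)u_\lambda^\circ$. The inversions of $w_0\tau_\lambda$ that are not inversions of $u_\lambda^\circ$ are the $Y^\gamma$ with $\gamma\in\Dp$ and $\lambda_\gamma=0$. There are $\ell(w_\lambda)$ of them, and each contributes $(1-t^{-1}Y^\gamma)/(1-Y^\gamma)$ to $D_\lambda$. By Lemma \ref{lem:FE} (1),
\begin{equation}\label{eq:Mdom}
\mathsf M_\lambda=\ev(\be\,h_\lambda)\prod_{\gamma\in\Dp,\ \lambda_\gamma=0}\frac{1-Y^\gamma}{1-tY^\gamma}.
\end{equation}

Recall that $Y^\gamma=t^{|\gamma|}Z^\gamma$. By Lemma \ref{lem:h} (2), all denominators in \eqref{eq:Mdom} are small with $h>0$, and those of $h_\lambda$ act invertibly on the vector $1\in\CA$. So $h_\lambda\cdot1$ is defined, and it is a joint eigenvector of $\BK[Y]$. By Lemma \ref{lem:h} (1) and \eqref{eq:Tmu} it lies in $e^{w_0\lambda}+\CA_{<\lambda}$. Hence $h_\lambda\cdot1=E_{w_0\lambda}$.

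The vector $\be\cdot E_{w_0\lambda}$ is $W$-invariant, and it is a joint eigenvector of $\BK[Y]^W$, since this algebra commutes with $\be$. Put $W_\lambda(t)=\sum_{w\in W_\lambda}t^{\ell(w)}$. By \eqref{eq:Tmu}, the vector lies in $W_\lambda(t)\sum_{\mu\in W\lambda}e^\mu+\CA_{<\lambda}$. It therefore equals $W_\lambda(t)P_\lambda$. At $Z=1$ the product in \eqref{eq:Mdom} is
\[
\prod_{\gamma\in\Dp,\ \lambda_\gamma=0}\frac{1-t^{|\gamma|}}{1-t^{|\gamma|+1}}=W_\lambda(t)^{-1},
\]
by Macdonald's product formula for the Poincar\'e polynomial. Thus $\mathsf M_\lambda|_{Z=1}=P_\lambda$, and Remark \ref{rem:conv} gives the first assertion.

For regular $\lambda$ we have $\Phi_w^\lambda=T_{ww_0}h_\lambda$. The same argument, applied to the coefficient of each $T_v$, gives the second assertion.\qed

\subsection{The class of the intersection cohomology module}

For a family $\mathbf k=(k_\gamma)_{\gamma\in\Dp}$ of nonnegative integers, put
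\[
\kappa(\mathbf k)=\sum_\gamma k_\gamma\gamma,\qquad d(\mathbf k)=\sum_\gamma k_\gamma(|\gamma|-1),\qquad\mathbf S^{\mathbf k}=\prod_\gamma\BP(\BC[z]_{\le k_\gamma}).
\]
If $\beta-\kappa(\mathbf k)\in Q_+^\vee$, define
\[
\iota_{\mathbf k}:\bM^{\beta-\kappa(\mathbf k)}\times\mathbf S^{\mathbf k}\to\bQ^\beta,\qquad\bigl(\phi,(g_\gamma)_\gamma\bigr)\mapsto\Bigl(\phi_i\prod_\gamma g_\gamma^{\la\gamma,\varpi_i\ra}\Bigr)_i .
\]
This is a finite map to the stratum of quasi-maps whose defect has degree $\kappa(\mathbf k)$.

\begin{thm}[\cite{FFKM,BFGM}]\label{thm:stalk}
On the stratum of $\bQ^\beta$ where the defect has degree $\kappa$, the odd cohomology sheaves of $\IC$ vanish. The one in degree $2d$ is of Hodge type $(d,d)$, and is
\[
\bigoplus_{\mathbf k:\ \kappa(\mathbf k)=\kappa,\ d(\mathbf k)=d}(\iota_{\mathbf k})_*\BQ(-d).
\]
\end{thm}

The functors $\mathrm{gr}^F_{-p}\mathrm{DR}$ are exact and commute with proper direct image (\cite{S}; see \cite{T} for the equivariant setting). So \eqref{eq:defIC} defines an additive function on equivariant complexes of mixed Hodge modules. It takes the value $\chi_\lambda(S)$ on $f_!\BQ_S$ (\cite{BSY}), and the twist $\BQ(-1)$ multiplies it by $t$. Since $\widetilde H$ is connected, the equivariant structures on the sheaves in Theorem \ref{thm:stalk} are unique. Therefore
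\begin{equation}\label{eq:ICsum}
\chi^{\IC}_\lambda(\bQ^\beta)=\sum_{\mathbf k}t^{d(\mathbf k)}\,\chi_\lambda\bigl(\bM^{\beta-\kappa(\mathbf k)}\times\mathbf S^{\mathbf k}\bigr).
\end{equation}

\begin{prop}\label{prop:H}
For $\lambda\in P$, the series $\mathsf H_\lambda=\sum_\beta\chi_\lambda^{\IC}(\bQ^\beta)Z^\beta$ satisfies
\begin{equation}\label{eq:H}
\mathsf H_\lambda=\mathsf M_\lambda\prod_{\gamma\in\Dp}\frac{(qY^\gamma;q)_{\lambda_\gamma-1}}{(t^{-1}Y^\gamma;q)_{\lambda_\gamma+1}}
=\frac{t^{\la\rho^\vee,\lambda\ra-\ell(w_0)}\,\ev(\be\,\sigma_{w_0\tau_\lambda})}{\prod_{\gamma\in\Dp}(1-t^{-1}Y^\gamma)(1-q^{\lambda_\gamma}t^{-1}Y^\gamma)}.
\end{equation}
\end{prop}

\begin{proof}
The map $\iota_{\mathbf k}$ extends to $\bQ^{\beta-\kappa(\mathbf k)}\times\mathbf S^{\mathbf k}$, and it pulls $\CO(\lambda)$ back to $\CO(\lambda)\boxtimes(\boxtimes_\gamma\CO(\lambda_\gamma))$. By additivity and the K\"unneth formula, each term of \eqref{eq:ICsum} factors. This gives $\mathsf H_\lambda=\mathsf M_\lambda\prod_\gamma G_{\lambda_\gamma}(t^{|\gamma|-1}Z^\gamma)$, where
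\[
G_l(s)=\sum_{n\ge0}s^n\sum_p(-t)^p\,\mathrm{ch}\,\chi\bigl(\BP(\BC[z]_{\le n}),\Omega^p(l)\bigr).
\]
The fixed point $[z^a]$ of $\BP(\BC[z]_{\le a+b})$ contributes
\[
q^{al}\prod_{j=1}^b\frac{1-tq^j}{1-q^j}\prod_{j=1}^a\frac{1-tq^{-j}}{1-q^{-j}}=\frac{(tq;q)_b}{(q;q)_b}\cdot(tq^l)^a\frac{(q/t;q)_a}{(q;q)_a}.
\]
By the $q$-binomial theorem,
\[
G_l(s)=\frac{(tqs;q)_\infty}{(s;q)_\infty}\cdot\frac{(q^{l+1}s;q)_\infty}{(tq^ls;q)_\infty}=\frac{(tqs;q)_{l-1}}{(s;q)_{l+1}}\qquad(l\in\BZ).
\]
Substituting $s=t^{|\gamma|-1}Z^\gamma=t^{-1}Y^\gamma$ gives the first equality. The second follows from \eqref{eq:M} and the identity $(s;q)_{l+1}=(1-s)(qs;q)_{l-1}(1-q^ls)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BFS}}

Write $Z_i=Z^{\alpha_i^\vee}$ and $\lambda_i=\la\alpha_i^\vee,\lambda\ra$, and put $\mathsf H'_\lambda=\mathsf H_\lambda\prod_{i\in I}(1-Z_i)$. Then $\chi^{\IC}_\lambda(\bQ^\beta)$ is the sum of the coefficients of $Z^{\beta'}$ in $\mathsf H'_\lambda$, over all $\beta'$ with $\beta-\beta'\in Q_+^\vee$. By Remark \ref{rem:conv}, it suffices to show that $\mathsf H'_\lambda$ has only small denominators, and to evaluate it at $Z=1$.

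\medskip\noindent\emph{Case 1: $\lambda\in P^+$.}
The first expression in \eqref{eq:H} gives
\[
\mathsf H'_\lambda=\mathsf M_\lambda\prod_{\gamma\in\Dp}\frac{(Y^\gamma;q)_{\lambda_\gamma}}{(qt^{-1}Y^\gamma;q)_{\lambda_\gamma}}\prod_{\gamma\in\Dp}\frac1{1-Y^\gamma}\prod_{\gamma\in\Dp,\ |\gamma|>1}\frac1{1-t^{-1}Y^\gamma}.
\]
All denominators here and in \eqref{eq:Mdom} are small. By Theorem \ref{thm:curves}, the value at $Z=1$ is \eqref{eq:main}.

\medskip\noindent\emph{Case 2: $\lambda\notin P^+$.}
For $u\in\widetilde W$, put $N_u=\ev(\be\sigma_u)\prod_{a\in\Inv(u)}(1-ta)$. By Lemma \ref{lem:tri} this is a Laurent polynomial in $Z$ over $\CA$. Now take $u=w_0\tau_\lambda$. By \eqref{eq:Inv}, each factor $1-ta$ with $a\in\Inv(u)$ is a monomial times one of the small binomials
\[
1-q^kt^{|\gamma|-1}Z^\gamma\ \ (k\ge1),\qquad1-q^kt^{|\gamma|+1}Z^\gamma .
\]
So by \eqref{eq:H}, $\mathsf H'_\lambda$ is a monomial times $N_u$, divided by small binomials and by $\prod_{i:\ \lambda_i\le0}(1-q^{\lambda_i}Z_i)$.

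Let $\lambda_i\le0$, and put $u'=w_0s_i\tau_\lambda$ and $b=q^{\lambda_i}a_i$. Then $u=(w_0s_iw_0)u'$, where $w_0s_iw_0$ is a simple reflection of $W$. The root $b$ is positive, and $u'(b)=w_0(a_i^{-1})$ is the simple root of that reflection. Hence $\Inv(u)=\Inv(u')\sqcup\{b\}$. By Lemma \ref{lem:FE} (1),
\[
N_u=(t-b)N_{u'}=t\,(1-q^{\lambda_i}Z_i)\,N_{u'} .
\]

Next choose $j\in I$ with $\lambda_j<0$. Then $a_j\in\Inv(u)$, so $\Inv(u)=\{a_j\}\sqcup s_j\Inv(us_j)$. By Lemma \ref{lem:FE} (2),
\[
N_u=(t-a_j)\,s_j(N_{us_j})=t\,(1-Z_j)\,s_j(N_{us_j}).
\]

The binomials $1-q^{\lambda_i}Z_i$ with $\lambda_i\le0$, together with $1-Z_j$, are pairwise coprime. So their product divides $N_u$. It follows that $\mathsf H'_\lambda$ has only small denominators and is divisible by $1-Z_j$. Its value at $Z=1$ is therefore zero.\qed

\begin{ex}
Let $G=SL_2$, so that $\bQ^{n\alpha^\vee}=\BP^{2n+1}$, and let $\lambda=2\varpi$. Here
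\[
P_\lambda=e^{2\varpi}+e^{-2\varpi}+\frac{(1+q)(1-t)}{1-qt}.
\]
The coefficient of $e^0$ in $\chi(\CO(2))-t\chi(\Omega^1(2))$ is $(1-t)(1+q+\dots+q^n)^2$. Its limit is
\[
\frac{1-t}{(1-q)^2}=\frac1{1-t}\cdot\frac{(t;q)_2}{(q;q)_2}\cdot\frac{(1+q)(1-t)}{1-qt},
\]
as \eqref{eq:main} predicts. For $\lambda=-\varpi$, formula \eqref{eq:H} gives
\[
\mathsf H_\lambda=\frac{t\,(e^\varpi+e^{-\varpi})}{(1-t^2Z)(1-q^{-1}t^2Z)}.
\]
The coefficient of $Z^n$ is divisible by $t^{2n+1}$, so it tends to zero.
\end{ex}

\end{document}
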